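\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Op}{Op}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bfm}{\mathbf{m}}

\title[Well-posedness for vacuum irrotational compressible Euler]{Local well-posedness down to the gallery wave threshold for the irrotational compressible Euler equations in a physical vacuum}
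\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study irrotational solutions of the compressible Euler equations with a physical vacuum boundary. Ifrim and Tataru proved local well-posedness for data more than one derivative above scaling. Avadanei showed that gallery waves prevent Strichartz estimates from gaining more than half a derivative, and reached this limit for the linearized equation on two explicit backgrounds. We show that the full nonlinear problem reaches it as well. For every adiabatic exponent and for large data, the equations are locally well-posed at every regularity more than half a derivative above scaling when $d\geq3$, and more than three quarters of a derivative above scaling when $d=2$. The main step is a Strichartz estimate, with only a logarithmic loss, on arbitrary irrotational backgrounds of that regularity. It relies on the fact that the rough part of the boundary metric oscillates in time, once a drift has been removed from the Lagrangian coordinates.
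\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

A gas surrounded by vacuum fills a bounded moving domain $\Omega_t\subset\R^d$, $d\ge2$, with boundary $\Gamma_t$. Its density and velocity solve
\begin{equation*}
\rho_t+\nabla\cdot(\rho v)=0,\qquad \rho(v_t+(v\cdot\nabla)v)+\nabla p=0,\qquad p=\rho^{\kappa+1},\quad\kappa>0.
\end{equation*}
We work in the physical vacuum regime, where the square of the sound speed is comparable to the distance to $\Gamma_t$.

The low regularity theory of this problem is due to Ifrim and Tataru \cite{IT}. It is based on energy estimates and needs a Lipschitz initial velocity. Avadanei \cite{Av1,Av2} asked whether dispersion lowers their threshold for irrotational flows, and determined the largest gain that Strichartz estimates could give. In this paper we obtain all of that gain, apart from the endpoint, for the nonlinear equations.

\subsection{The good variables}
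With $r=\frac{\kappa+1}{\kappa}\rho^\kappa$ and $D_t=\partial_t+v\cdot\nabla$, the irrotational system reads
\begin{equation}\label{Euler}
D_tr+\kappa r\nabla\cdot v=0,\qquad D_tv+\nabla r=0,\qquad\curl v=0,
\end{equation}
and $r$ vanishes simply on $\Gamma_t$. The linearized system, with source terms, is
\begin{equation}\label{lin}
\begin{cases}
D_ts+w\cdot\nabla r+\kappa s\nabla\cdot v+\kappa r\nabla\cdot w=f,\\
D_tw+(w\cdot\nabla)v+\nabla s=g,\qquad\curl w=0.
\end{cases}
\end{equation}
Throughout the paper,
\[
n=d-1,\qquad \alpha=\frac1\kappa-1>-1.
\]

\subsection{Function spaces and energies}
Following \cite{IT}, we set
\[
\|(s,w)\|_{\cH}^2=\int_\Omega r^\alpha(|s|^2+\kappa r|w|^2)\,dx,\qquad
\|(s,w)\|^2_{\cH^{2k}}=\sum_{\substack{0\le a\le k\\ |\beta|\le k+a}}\|r^a\partial^\beta(s,w)\|_\cH^2
\]
for integer $k$, and interpolate for other $k$. The exponent that is critical for the scaling $(r,v)\mapsto(\lambda^{-2}r,\lambda^{-1}v)(\lambda t,\lambda^2x)$ is
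\[
2k_0=d+1+\frac1\kappa=d+2+\alpha .
\]
For $k>k_0$, the state space $\bH^{2k}$ consists of the pairs $(r,v)\in\cH^{2k}$ in which $r$ is a nondegenerate defining function of a Lipschitz domain. Its topology is recalled in Section~\ref{s:prelim}. The main theorem of \cite{IT} is local well-posedness in $\bH^{2k}$ for
\[
2k>2k_0+1.
\]

We use the control parameter
\[
B(t)=1+\|r(t)\|_{C^{3/2}(\Omega_t)}+\|v(t)\|_{C^1(\Omega_t)},
\]
which dominates the one in \cite{IT}. Uniformity of constants is expressed as follows.

\begin{definition}
A state $(r,v)$ on $\Omega$ is \emph{$M$-admissible} if
\[
\operatorname{diam}\Omega\le M,\qquad r|_\Gamma=0,\qquad r\ge M^{-1}\dist(\cdot,\Gamma),\qquad\|r\|_{C^{5/4}}+\|v\|_{C^{3/4}}\le M,
\]
and, for each $x_0\in\Gamma$, the set $\Omega\cap\{|x-x_0|<1/M\}$ is the part of this ball lying above a $1$-Lipschitz graph in some orthonormal frame.
\end{definition}

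By the Morrey embeddings of \cite{IT}, every state in $\bH^{2k}$ with $2k>2k_0+\frac12$ and bounded domain is $M$-admissible for some $M$.

\subsection{Main results}
Let $q_d=2$ for $d\ge3$ and $q_2=4$. Our first result concerns the nonlinear problem.

\begin{theorem}\label{t:lwp}
Let $\kappa>0$ and
\begin{equation}\label{range}
2k>2k_0+\tfrac12\quad\text{if }d\ge3,\qquad\qquad 2k>2k_0+\tfrac34\quad\text{if }d=2.
\end{equation}
Fix $q\in(q_d,\infty)$ with $2k>2k_0+1-\frac1q$. For every $M$ there is $T>0$ with the following property. Each $M$-admissible irrotational state $(r_0,v_0)\in\bH^{2k}$ of norm at most $M$ is the initial value of a solution of \eqref{Euler} with
\[
(r,v)\in C([0,T];\bH^{2k}),\qquad B\in L^q(0,T).
\]
The solution is unique among nondegenerate solutions with $B\in L^1$. It depends continuously on the data in the $\bH^{2k}$ topology.
\end{theorem}

For $d\geq 3$ the initial velocity may thus be barely better than $C^{3/4}$, and the initial boundary barely better than $C^{5/4}$.

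Our second result is the linear estimate behind Theorem~\ref{t:lwp}. An acoustic wave of time frequency $\lambda$ varies on the spatial scale
\[
\delta_\lambda=\lambda^{-1}(r+\lambda^{-2})^{1/2}.
\]
Accordingly, we define
\begin{equation}\label{Z}
Z_i=Z_i^\lambda(s,w)=\|\delta_\lambda^{\,i-3/2}\nabla^is\|_{L^\infty(\Omega)}+\|\delta_\lambda^{\,i-1}\nabla^iw\|_{L^\infty(\Omega)}.
\end{equation}

\begin{theorem}\label{t:str}
Let $q\in(q_d,\infty)$ and $J\ge3$. Let $(r,v)$ be a smooth solution of \eqref{Euler} on a compact interval $I$, $M$-admissible at each time, with $\int_IB^2\,dt\le1$. Then every smooth solution of \eqref{lin} satisfies, for all $\lambda\ge2$,
\begin{equation}\label{str}
\|(s,w)\|_{L^q(I;C^{3/2}\times C^1)}+\|Z^\lambda_0\|_{L^q(I)}\lesssim\lambda^{2k_0+1-\frac1q}(\log\lambda)^2E+\|Z^\lambda_J\|_{L^q(I)},
\end{equation}
where $E=\|(s,w)\|_{L^\infty\cH}+\|(f,g)\|_{L^1\cH}$. The constant depends only on $d,\kappa,q,J,M$.
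\end{theorem}

The last term in \eqref{str} accounts for frequencies above $\lambda$. For large $J$ it is negligible on solutions of frequency at most $\lambda^{1-\varepsilon}$. Sobolev embedding alone gives \eqref{str} with the power $\lambda^{2k_0+1}$.

\begin{remark}
By the counterexamples of \cite{Av1,Av2}, for $q\geq q_d$ the bound $\|\nabla w\|_{L^qL^\infty}\lesssim\|(s,w)(0)\|_{\cH^{2k}}$ fails when $2k<2k_0+1-\frac1q$. This is the exponent in \eqref{str}. Hence \eqref{range} is the whole open range in which these Strichartz estimates can control $B$. We do not treat the endpoint, and we do not prove nonlinear ill-posedness below it.
\end{remark}

\subsection{Further historical comments}
Well-posedness at high regularity was proved in Lagrangian coordinates by Coutand and Shkoller \cite{CS} and by Jang and Masmoudi \cite{JM}. The Eulerian theory of \cite{IT} was extended to variable entropy by Liu and Luo \cite{LL}. Avadanei proved the optimal linear Strichartz estimates, up to endpoints, for the flat model $r=x_d$, $v=0$ in \cite{Av1}, and for an isotropic affine solution in \cite{Av2}. We borrow the decomposition into gallery modes from those papers. There it comes from an exact separation of variables.

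The use of Strichartz estimates to lower the regularity for quasilinear wave equations goes back to Bahouri and Chemin \cite{BC} and Tataru \cite{Ta}. Rough coefficients normally cause a loss of derivatives. Smith and Tataru \cite{ST} removed this loss by using the equation satisfied by the metric. Theorem~\ref{t:lwp} plays the role of their theorem for the physical vacuum, although the mechanism is different.

Each gallery mode behaves like a gravity water wave. The closest work in method is therefore that of Alazard, Burq and Zuily \cite{ABZ} and of Ai \cite{Ai1,Ai2}. Measured in derivatives of the boundary velocity, Ai gained $\frac18$ for one dimensional surfaces and $\frac15$ in higher dimensions; the gains in \eqref{range} correspond to $\frac18$ and $\frac14$. We use three ideas from \cite{Ai1}: the boundary velocity is a material derivative up to a smoother term; the Lagrangian flow should be started at a well-chosen time; and, as in \cite{Ta}, the time interval should be divided according to the size of the coefficients. To remove the remaining loss we integrate in time once more, correct the coordinates, and apply a normal form in the spirit of Shatah \cite{Sh}. Coordinates in which the advection velocity is quadratic appear, for a different purpose, in Wu's work \cite{Wu}.

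\subsection{An outline of the paper}
Section~\ref{s:prelim} collects the results of \cite{IT} and some standard tools. In Section~\ref{s:coord} we introduce coordinates $(y,z)$ that are Lagrangian on the boundary $z=0$.

In Section~\ref{s:osc} we show that the part of the boundary flow at spatial frequency $K$ oscillates in time, up to a drift with velocity $O(K^{-3/2}B^2)$. Section~\ref{s:bdry} uses this to prove a Strichartz estimate for a single mode of time frequency $\mu$. Coefficients of spatial frequency below $\mu^{4/3}$ are smooth enough for a wave packet parametrix. Above $\mu^{4/3}$, we remove the drift by a change of variables and the oscillation by a normal form. The two ranges meet exactly when $B\in L^2$ and $v\in L^\infty C^{3/4}$, which is the regularity $2k=2k_0+\frac12$.

In Section~\ref{s:modes} we show that the modes of index about $N$ decouple up to errors of size $N^2B$. This forces us to use $N^2$ time intervals. However, at a given time frequency these modes have tangential frequency $N$ times smaller than the lowest mode, and Bernstein's inequality pays for the intervals. We prove Theorem~\ref{t:str} in Section~\ref{s:str} and Theorem~\ref{t:lwp} in Section~\ref{s:lwp}.

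\section{Preliminaries}\label{s:prelim}

Implicit constants may depend on $d,\kappa,q,k,M$ and on the number of derivatives involved. We often write $u=(r,v)$. Smooth means smooth up to the boundary.

\subsection{Energy and distance functional estimates}
A sequence $u_j$ converges to $u$ in $\bH^{2k}$ if the $r_j$ are uniformly nondegenerate, $r_j\to r$ in the Lipschitz norm, and for each $\varepsilon>0$ there are smooth $\tilde u_j\to\tilde u$ in $C^\infty$ with $\|u_j-\tilde u_j\|_{\cH^{2k}(\Omega_j)}\le\varepsilon$ and $\|u-\tilde u\|_{\cH^{2k}(\Omega)}\le\varepsilon$. Two states are compared by
\[
D(u_1,u_2)=\int_{\Omega_1\cap\Omega_2}(r_1+r_2)^\alpha\big(|r_1-r_2|^2+\kappa(r_1+r_2)|v_1-v_2|^2\big)\,dx.
\]

\begin{theorem}[Ifrim--Tataru \cite{IT}]\label{t:IT}\leavevmode
\begin{enumerate}
\item[a)] Smooth admissible data generate a smooth solution. It can be continued as long as it stays uniformly admissible and $B\in L^1$.
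\item[b)] A smooth $M$-admissible solution with $\int B\,dt\le1$ satisfies $\|u(t)\|_{\cH^{2J}}\lesssim\|u(0)\|_{\cH^{2J}}$ for each integer $J\ge0$.
\item[c)] Two such solutions, with $r_1$ and $r_2$ close in the Lipschitz norm, satisfy $D(u_1,u_2)(t)\lesssim D(u_1,u_2)(0)$.
\item[d)] Nondegenerate solutions with $B\in L^1$ are determined by their initial data.
\end{enumerate}
\end{theorem}

These are Theorems 1--5 of \cite{IT}. The parameter $A$ of that paper is made small there by localization; for $M$-admissible states it is small on balls whose radius depends only on $M$. The vorticity equation propagates the condition $\curl v=0$.

We also record that, for large even $J$ and some $C=C(d,\kappa)$,
\begin{equation}\label{emb}
\|\nabla^Ju\|_{L^\infty}\lesssim\|u\|_{\cH^{2J+C}},\qquad\|r^{J/2}\nabla^Ju\|_{L^\infty}\lesssim\|u\|_{\cH^{J+C}}.
\end{equation}
The first bound is the Morrey embedding of \cite[Section 2]{IT}. The second is Sobolev's inequality on interior balls of radius comparable to $r$.

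\subsection{Regularizing kernels}
We need a version of the regularization in \cite{IT} that preserves irrotationality.

\begin{lemma}\label{l:reg}
Let $u_0$ be as in Theorem~\ref{t:lwp}, and fix an integer $J_0>k$. For large integers $h$ there are smooth, irrotational, uniformly admissible states $u_0^h$ converging to $u_0$ in $C^{5/4}\times C^{3/4}$, whose boundaries are within $O(2^{-5h/2})$ of $\Gamma_0$, such that
\[
\|u_0^h\|_{\cH^{2J}}\lesssim_J2^{2h(J-k)}c_h\quad(J\ge J_0),\qquad D(u_0^h,u_0^{h+1})\lesssim2^{-4hk}c_h^2.
\]
Here $(c_h)$ is a slowly varying frequency envelope of $u_0$, with $\|c_h\|_{\ell^2}\lesssim1$.
\end{lemma}

\begin{proof}
Apart from irrotationality, this is the content of \cite[Propositions 2.10 and 2.11]{IT}, where $u_0^h=\Psi^hu_0$. Those bounds follow from three properties of the kernel of $\Psi^h$. Let $\lambda=2^h$, set $r=0$ outside $\Omega$, and let $x$ be within $c\lambda^{-2}$ of $\Omega$.
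\begin{itemize}
\item The kernel is supported within $O(\delta_\lambda(x))$ of $x$, in a region where $r\approx r(x)+\lambda^{-2}$.
\item Its derivatives of order $i$ are $O(\delta_\lambda^{-d-i})$.
\item It reproduces polynomials up to a large fixed degree.
\end{itemize}
We construct kernels with these properties, matrix valued in the case of $v$, that map gradients to gradients.

Choose a smooth $\tilde\delta\approx\delta_\lambda$ with $|\nabla^i\tilde\delta|\lesssim\delta_\lambda^{1-i}$, and a fixed smooth vector field $\mathbf e$ pointing strictly inward along $\Gamma$. Choose $\vartheta\in C_c^\infty(\R\times\R^d)$, supported in $\{1<a_0<2,\ |a'|<c\}$, with $\int\vartheta P\,da=P(0)$ for all polynomials $P$ up to a large degree. Put $T_a(x)=x+\tilde\delta(x)(a_0\mathbf e(x)+a')$ and
\[
\Psi^hr=\int (r\circ T_a)\,\vartheta(a)\,da,\qquad\Psi^hv=\int(DT_a)^T(v\circ T_a)\,\vartheta(a)\,da .
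\]
The substitution $a'\mapsto T_a(x)$ gives the first two properties. If $r$ and $v$ are polynomials, then $r\circ T_a$ and $(DT_a)^T(v\circ T_a)$ are polynomials in $a$, and $T_0$ is the identity. This gives the third property. Finally, $\Psi^hv$ is an average of pullbacks of the closed form $v\cdot dx$, so it is irrotational.
\end{proof}

\subsection{Interpolation inequalities}

\begin{lemma}\label{l:cell}
On an $M$-admissible state, for $\lambda\ge2$, $J\ge3$ and $0\le i\le J$,
\begin{align}
Z_i+\|s\|_{C^{3/2}}+\|w\|_{C^1}&\lesssim Z_0+Z_J,\label{c1}\\
Z_0&\lesssim\lambda^{2k_0+1}\|(s,w)\|_\cH+Z_J,\label{c2}\\
\|s\|_{C^{5/4}}+\|w\|_{C^{3/4}}+\lambda^{5/2}\|s\|_{L^\infty(r\lesssim\lambda^{-2})}&\lesssim\lambda^{2k_0+\frac12}\|(s,w)\|_\cH+Z_J,\label{c3}\\
\|(s,w)\|_\cH+\|\delta_\lambda\nabla s\|_{L^2(r^\alpha)}&\lesssim\|(s,w)\|_{\cH(r\gtrsim\lambda^{-2})}+Z_J.\label{c4}
\end{align}
If the suprema in $Z_0$ are restricted to $\{r\gtrsim\eta\}$, then $\lambda^{2k_0+1}$ in \eqref{c2} can be replaced by $C_\eta\lambda^{2k_0}$.

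Suppose that $(s,w)$ is defined on the $c\lambda^{-2}$-neighborhood of $\Omega$, and that $Z_J$ is computed there, with $\delta_\lambda=\lambda^{-2}$ outside $\Omega$. Then the H\"older norms above may be taken over that neighborhood.
\end{lemma}

\begin{proof}
For $x\in\overline\Omega$, let $\delta=\delta_\lambda(x)$, and let $C_x$ be the part of $\Omega$ within $c\delta$ of $x$. On $C_x$ we have $\delta_\lambda\approx\delta$. The set $C_x$ is star-shaped with respect to a ball $C_x'$ of radius $\approx\delta$ on which $r\approx(\lambda\delta)^2$. Comparison with an averaged Taylor polynomial gives
\begin{equation}\label{cell}
\delta^i\|\nabla^iF\|_{L^\infty(C_x)}\lesssim\delta^{-d/2}\|F\|_{L^2(C_x')}+\delta^J\|\nabla^JF\|_{L^\infty(C_x)}.
\end{equation}
This bounds $Z_i$. For the H\"older norms, we use the next derivative for points closer than $c\delta$, and the triangle inequality otherwise. This proves \eqref{c1}.

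The first term on the right of \eqref{cell} is $O(\delta^{-d/2}(\lambda\delta)^{-\alpha}\|(s,w)\|_\cH)$ for $F=s$. The same holds for $F=w$ with $\alpha+1$ in place of $\alpha$. After multiplication by the required power of $\delta$, the worst case is $\delta=\lambda^{-2}$, which gives \eqref{c2} and \eqref{c3}. In the interior $\delta\approx\lambda^{-1}$, and the factor in \eqref{c2} becomes $\lambda^{(d+3)/2}\le\lambda^{2k_0}$.

Since $\int_{C_x}r^\alpha\approx\int_{C_x'}r^\alpha$, and likewise for $r^{\alpha+1}$, square summation of \eqref{cell} over a cover of bounded overlap gives \eqref{c4}. For the last statement, replace $C_x$ by the full ball when $x\in\Gamma$.
\end{proof}

\subsection{Functional calculus}
Let $\varrho$ be a function and $\gamma$ a real symmetric matrix on $\R^n$, both bounded and uniformly positive. The operator
\[
Q=-\varrho^{-1}\partial_i\varrho\gamma^{ij}\partial_j
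\]
is self-adjoint on $L^2(\varrho\,dy)$. We write $|\xi|_\gamma^2=\gamma^{ij}\xi_i\xi_j$, and we let $L\ge1$.

The heat kernel of $Q$ is positive, has mass one and obeys Gaussian bounds \cite{SC}. Consequently, by \cite{DOS}, for even $F\in C_c^\infty(\R)$,
\begin{equation}\label{bern}
\|F(\sqrt Q/L)\|_{L^\infty\to L^\infty}\lesssim1,\qquad\|F(\sqrt Q/L)\|_{L^2\to L^\infty}\lesssim L^{n/2}.
\end{equation}
If $(\varrho,\gamma)$ is bounded in $C^{1/4}$, the Schauder estimate \cite[Theorem 8.32]{GT} also gives
\begin{equation}\label{grad}
\|\nabla F(\sqrt Q/L)\|_{L^\infty\to L^\infty}\lesssim L.
\end{equation}
From now on, unlabeled norms are $L^2$ norms or $L^2$ operator norms.

\begin{lemma}\label{l:fc}
Let $F$ be smooth and supported in a fixed compact subset of $(0,\infty)$, and let $\cR=(1+L^{-2}Q)^{-1}$.
\begin{enumerate}
\item[a)] If the coefficients depend on $t$ and $|\partial_t(\varrho,\gamma)|\lesssim B$, then
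\begin{equation}\label{res}
\|(\partial_t\cR)\phi\|\lesssim B\min(\|\phi\|,L^{-1}\|\nabla\phi\|),\qquad\|\partial_tF(\sqrt Q/L)\|\lesssim B\|F\|_{H^2}.
\end{equation}
If $F$ takes values in the operators between two Hilbert spaces, and $\|F^{(i)}\|\lesssim N^i$ for $i\le3$ and some $N\geq1$, then $\|\partial_tF(\sqrt Q/L)\|\lesssim N^2B$.
\item[b)] With $\Op_L(p)=p(y,D/L)$, we have
\[
\|F(\sqrt Q/L)-\Op_L(F(|\xi|_\gamma))\|\lesssim_F L^{-1/2}\|(\varrho,\gamma)\|_{C^{1/2}}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
a) Let $u=\cR\phi$. Differentiating $\varrho(u-\phi)=L^{-2}\partial_i(\varrho\gamma^{ij}\partial_ju)$ in $t$ and testing against $\partial_tu$ gives
\[
\|\partial_tu\|\lesssim B(\|u-\phi\|+L^{-1}\|\nabla u\|).
\]
The first bound follows by the spectral theorem. Next write $F(x)=F_1((1+x^2)^{-1})$ and use Fourier inversion. Since $\|\partial_te^{i\tau\cR}\|\lesssim B|\tau|$,
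\[
\|\partial_tF(\sqrt Q/L)\|\lesssim B\int|\tau|\,\|\widehat{F_1}(\tau)\|\,d\tau .
\]
In the scalar case the integral is $O(\|F\|_{H^2})$. In the other case $\|\widehat{F_1}(\tau)\|\lesssim(1+|\tau|/N)^{-3}$.

b) Let $\varepsilon=\min(1,L^{-1/2}\|(\varrho,\gamma)\|_{C^{1/2}})$. By a), applied along a segment, mollifying the coefficients on the scale $L^{-1}$ changes both operators by $O(\varepsilon)$. After rescaling to $L=1$, all derivatives of the mollified coefficients are $O(\varepsilon)$. For nonreal $\zeta$ in a bounded set, the Calder\'on--Vaillancourt theorem then gives
\[
(Q-\zeta)\Op_1\big((|\xi|_\gamma^2-\zeta)^{-1}\big)=1+O(\varepsilon|\operatorname{Im}\zeta|^{-C}).
\]
The Helffer--Sj\"ostrand formula finishes the proof.
\end{proof}

For symbols supported in a fixed compact set in $\xi$, Schur's test gives
\begin{equation}\label{schur}
\begin{gathered}
\|\Op_L(p)\|+\|\Op_L(p)\|_{L^\infty\to L^\infty}\lesssim\|p\|_{L^\infty},\\
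\|\Op_L(p_1)\Op_L(p_2)-\Op_L(p_1p_2)\|\lesssim L^{-\beta}\|p_1\|_{L^\infty}\|p_2\|_{\dot C^\beta},\qquad0<\beta\le1.
\end{gathered}
\end{equation}
It also shows that $\Op_L(p)$ differs from the Weyl quantization by $O(L^{-1}\|\nabla_yp\|_{L^\infty})$. Here the symbol norms are taken in $y$, with values in $C_\xi^{n+2}$.

\section{Coordinates near the free boundary}\label{s:coord}

In Sections~\ref{s:coord}--\ref{s:str}, $(r,v)$ is as in Theorem~\ref{t:str}. We first record two identities. From \eqref{Euler},
\begin{equation}\label{transport}
\frac d{dt}\int r^\alpha F\,dx=\int r^\alpha(D_tF+\kappa F\nabla\cdot v)\,dx.
\end{equation}
Since $\kappa(\alpha+1)=1$, the first equation in \eqref{lin} then gives, for test functions $\theta$ that need not vanish on $\Gamma_t$,
\begin{equation}\label{weak}
\frac d{dt}\int r^\alpha s\theta\,dx=\int r^\alpha(\kappa r\,w\cdot\nabla\theta+sD_t\theta+f\theta)\,dx .
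\end{equation}

Fix a small radius $\varepsilon_0=\varepsilon_0(M)$. As $B\ge1$, we have $|I|\le1$. After dividing $I$ into $O(1)$ pieces, we may assume that $|I|$, and hence $\int_IB\le|I|^{1/2}$, is small in terms of $\varepsilon_0$. Let $t_0\in I$ be a point where $B$ is minimal, so that
\begin{equation}\label{t0}
B(t_0)\le B(t),\qquad t\in I.
\end{equation}

Take a point of $\Gamma_{t_0}$ as the origin, and rotate so that $\bn_*=\nabla r(t_0,0)$ points in the $x_d$ direction. Parametrize $\Gamma_{t_0}$ as a graph $y\mapsto X(t_0,y)$ over $\{|y|<8\varepsilon_0\}\subset\R^n$. Let $X(t,y)\in\Gamma_t$ be the particle trajectories, and set
\[
\bv=v(t,X),\qquad\bn=\nabla r(t,X).
\]
On $\Gamma_t$ we have $D_t\nabla r=-(\nabla v)^T\nabla r-\kappa(\nabla\cdot v)\nabla r$. Therefore
\begin{equation}\label{kin}
\partial_tX=\bv,\qquad\partial_t\bv=-\bn,\qquad\bn\cdot\partial_iX=0,\qquad|\partial_t\nabla X|+|\partial_t\bn|\lesssim B.
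\end{equation}
In particular $(\nabla X,\bn)$ stays close to a constant invertible matrix.

Let $\varphi_z$ be a standard mollifier on the scale $z$. For $|y|<4\varepsilon_0$ and $0\le z<4\varepsilon_0$, define
\[
x=\cX(t,y,z)=X(t,y)+z\,(\varphi_z*\bn)(t,y).
\]
With $\varkappa=\min(z^{1/4},z^{1/2}B)$, the H\"older bounds on $\nabla r$ and \eqref{kin} give
\begin{equation}\label{DX}
D\cX=(\nabla X,\bn)+O(\varkappa),\qquad r=|\bn|^2z\,(1+O(\varkappa)),\qquad\partial_t\cX-v\circ\cX=O(zB).
\end{equation}
Thus $(y,z)$ are uniformly bi-Lipschitz coordinates. In these coordinates
\begin{equation}\label{forms}
\begin{gathered}
D_t=\partial_t+O(zB)\cdot\nabla_{y,z},\qquad r^\alpha dx=\mathfrak j\,\varrho\,z^\alpha\,dy\,dz,\qquad\mathfrak j=1+O(\varkappa),\\
r\,\nabla_xF_1\cdot\nabla_xF_2=z\big(\partial_zF_1\partial_zF_2+\gamma^{ij}\partial_iF_1\partial_jF_2\big)+O(z\varkappa|\nabla F_1||\nabla F_2|),
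\end{gathered}
\end{equation}
where the coefficients
\[
\varrho=|\bn|^{2\alpha}|\det(\nabla X,\bn)|,\qquad\gamma=|\bn|^2(\nabla X^T\nabla X)^{-1}
\]
depend only on $(t,y)$.

We extend these coefficients to $y\in\R^n$. Let $\zeta(y,z)$ be a cutoff equal to one for $|y|,z\le\varepsilon_0$ and supported in $|y|,z<2\varepsilon_0$. We write $\zeta$ also for its restriction to $z=0$. With a prime denoting the first $n$ components, put
\[
Y=y+\int_{t_0}^t\zeta\bv'\,dt,\qquad\bN=\bn_*+\zeta(\bn-\bn_*),\qquad\bfm=(\nabla Y,\bN).
\]
Then $\bfm$ is uniformly close to $(\mathrm{Id},\bn_*)$, and $|\partial_t\bfm|\lesssim B$. For $|y|<\varepsilon_0$ we have $(Y,\bN)=(X',\bn)$, and the relation $\bn\cdot\partial_iX=0$ determines $\nabla X_d$. Hence, in that region,
\begin{equation}\label{cov}
\varrho=\varrho_*(\bN)\det\nabla Y,\qquad\gamma=(\nabla Y)^{-1}\gamma_*(\bN)(\nabla Y)^{-T}
\end{equation}
for certain smooth functions $\varrho_*,\gamma_*$. We use \eqref{cov} to define $\varrho(\bfm)$ and $\gamma(\bfm)$ on all of $\R^n$, and let $Q(t)$ be the associated operator.

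\section{Time oscillations of the boundary}\label{s:osc}

Let $P_K=\pi_K(D_y)$, with $K\ge2$ dyadic, be the usual Littlewood--Paley projectors. Set
\[
\beta_K(t)=\min(B(t),K^{1/4}),
\]
so that $|P_K(\zeta\bv)|\lesssim K^{-1}\beta_K$. We show that $P_K(\zeta\bv)$ can be integrated twice in time, with a gain of $K^{-1/2}$ each time, up to quadratic errors.

\begin{proposition}\label{p:osc}
There are functions $\Xi_K,\Upsilon_K,U_K,\tilde U_K$, localized at frequency $|\xi|\approx K$, such that
\begin{equation}\label{osc1}
P_K(\zeta\bv)=\partial_t\Xi_K+U_K,\qquad\Xi_K=\partial_t\Upsilon_K+\tilde U_K,
\end{equation}
and
\begin{equation}\label{osc2}
|\Xi_K|\lesssim K^{-\frac32}\beta_K,\quad|\Upsilon_K|\lesssim K^{-2}\beta_K,\quad|U_K|\lesssim K^{-\frac32}B^2,\quad|\tilde U_K|\lesssim K^{-2}B\beta_K .
\end{equation}
The drift $W_K=P_KY-\Xi_K'$ satisfies
\begin{equation}\label{drift}
|W_K|\lesssim K^{-\frac32}\beta_K,\qquad|\partial_tW_K|\lesssim K^{-\frac32}B^2.
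\end{equation}
Moreover, $\|\bfm\|_{C^{1/4}}\lesssim1$ and $\|\bfm\|_{C^{1/2}}\lesssim B$.
\end{proposition}

\begin{proof}
Let $B_1=B+\sup\|\nabla X\|_{C^{1/2}}$, where the supremum is over the charts centered at all points of $\Gamma_{t_0}$. Call a function of time \emph{oscillatory} if it has a decomposition as in \eqref{osc1}--\eqref{osc2}, but with the weaker bound $K^{-3/2}BB_1$ for $U_K$. By the product rule, this class is stable under multiplication by functions $c(t)$ with $|c|\lesssim1$ and $|\dot c|\lesssim B$.

We first prove that $P_K(\zeta\bv)(t,y_0)$ is oscillatory, uniformly in $y_0$. If $|y_0|\ge3\varepsilon_0$, it is $O(K^{-2})$ and there is nothing to prove. So let $|y_0|<3\varepsilon_0$, and let the subscript $0$ denote evaluation at $(t,y_0)$. In Steps 1--3, $\varrho$ and $\gamma$ are the coefficients before extension. By \eqref{kin}, it suffices to treat the scalar products of $P_K(\zeta\bv)_0$ with $\bn_0$ and with $(\partial_iX)_0$.

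\medskip
\emph{Step 1: the normal component.} Write $P_K=K^{-1}\sum_iP_K^i\partial_i$, where the $P_K^i$ are multipliers of the same type as $P_K$. Differentiating $\bn\cdot\partial_iX=0$ in time gives $\bn\cdot\partial_i\bv=-\partial_iX\cdot\partial_t\bn$. Freezing $\bn$ and $\partial_iX$ at $y_0$ costs $O(|y-y_0|^{1/2}BB_1)$. Also $P^i_K(\bv\,\partial_i\zeta)=O(K^{-1}B)$. Hence
\[
\bn_0\cdot P_K(\zeta\bv)_0=-\sum_i(\partial_iX)_0\cdot\partial_t\big[K^{-1}P_K^i(\zeta\bn)\big]_0+O(K^{-3/2}BB_1).
\]
The bracket is $O(K^{-3/2}\beta_K)$, and it is the time derivative of $-K^{-1}P^i_K(\zeta\bv)=O(K^{-2}\beta_K)$. So the normal component is oscillatory.

\medskip
\emph{Step 2: a test function.} Let $\mathcal G(z)$ be the decaying solution of
\[
(z^{\alpha+1}\mathcal G')'=z^{\alpha+1}\mathcal G,\qquad\lim_{z\to0}\kappa z^{\alpha+1}\mathcal G'=-1.
\]
It is a multiple of $z^{-\alpha/2}\mathsf K_{\alpha/2}(z)$, where $\mathsf K$ is the modified Bessel function. Thus, for all $i\geq 0$,
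\[
z^\alpha|(z\partial_z)^i\mathcal G|\lesssim(1+z^\alpha+|\log z|)e^{-z/2};
\]
see \cite[Chapter 10]{DLMF}. Define
\[
\Theta(t,y,z)=(2\pi)^{-n}\int e^{i(y-y_0)\cdot\xi}\,\pi_K(\xi)\,|\xi|_{\gamma_0}^\alpha\,\mathcal G(|\xi|_{\gamma_0}z)\,d\xi .
\]
Then $\int\Theta\,dy=0$. With $\mathrm d=|y-y_0|+z$, integration by parts in $\xi$ gives
\begin{equation}\label{Theta}
\iint(1+K\mathrm d)\big(|\Theta|+z|\nabla\Theta|+B^{-1}|\partial_t\Theta|\big)z^\alpha\,dy\,dz\lesssim K^{-1}.
\end{equation}
The equation for $\mathcal G$ shows that, for smooth compactly supported $F$,
\begin{equation}\label{green}
\kappa\iint z^{\alpha+1}\big(\partial_zF\,\partial_z\Theta+\gamma_0^{ij}\partial_iF\,\partial_j\Theta\big)\,dy\,dz=P_K(F|_{z=0})(y_0).
\end{equation}

\medskip
\emph{Step 3: the tangential components.} Let $\theta=\varrho_0^{-1}\zeta\Theta$, regarded as a function of $(t,x)$, and put
\[
\Xi=\int r^\alpha(\nabla r-\bn_0)\theta\,dx,\qquad\Upsilon=-\int r^\alpha(v-\bv_0)\theta\,dx.
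\]
We have $|\nabla r-\bn_0|\lesssim\min(B\mathrm d^{1/2},\mathrm d^{1/4})$ and $|v-\bv_0|\lesssim\min(B\mathrm d,\mathrm d^{3/4})$. Also $D_t(v-\bv_0)=-(\nabla r-\bn_0)$. So \eqref{transport}, \eqref{forms} and \eqref{Theta} give
\[
|\Xi|\lesssim K^{-3/2}\beta_K,\qquad|\Upsilon|\lesssim K^{-2}\beta_K,\qquad|\Xi-\dot\Upsilon|\lesssim K^{-2}B\beta_K.
\]
Thus $\dot\Xi$ is oscillatory.

Each pair $(\partial_{x_l}r,\partial_{x_l}v)$ solves \eqref{lin} without sources, and $\partial_{x_l}v=\nabla v_l$ because the flow is irrotational. We may use $\theta$ in \eqref{weak}: by \eqref{Theta}, the errors caused by cutting it off near $z=0$ tend to zero. Together with \eqref{transport} we obtain
\begin{align*}
\dot\Xi={}&\kappa\int r^{\alpha+1}(\nabla\theta\cdot\nabla)v\,dx+\int r^\alpha(\nabla r-\bn_0)D_t\theta\,dx\\
&-\dot\bn_0\int r^\alpha\theta\,dx-\kappa\bn_0\int r^\alpha\theta\,\nabla\cdot v\,dx .
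\end{align*}
In the first term we use \eqref{forms} and freeze $\varrho,\gamma$ at $y_0$. The relative error in the integrand is $O(\mathrm d^{1/2}B_1)$, so the total error is $O(K^{-3/2}BB_1)$. Moving $\zeta$ from $\Theta$ to $v-\bv_0$ costs $O(K^{-2}B)$. By \eqref{green} and $P_K\zeta=O(K^{-2})$, the first term therefore equals
\[
P_K(\zeta\bv)_0+O(K^{-3/2}BB_1).
\]
The second term is $O(K^{-3/2}B^2)$. In the third, $\int\Theta\,dy=0$ gives $\int r^\alpha\theta\,dx=O(K^{-3/2}B_1)$. The fourth is orthogonal to $(\partial_iX)_0$. Hence
\[
(\partial_iX)_0\cdot P_K(\zeta\bv)_0=(\partial_iX)_0\cdot\dot\Xi+O(K^{-3/2}BB_1),
\]
which is oscillatory.

\medskip
\emph{Step 4: the bound for $B_1$.} Applying a slightly wider projector in $y_0$, we obtain \eqref{osc1} with frequency localized terms. Since $P_KY(t_0)=0$,
\begin{equation}\label{WK}
W_K(t)=-\Xi_K'(t_0)+\int_{t_0}^tU'_K\,dt .
\end{equation}
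By \eqref{t0}, it follows that $\|\nabla Y(t)\|_{C^{1/2}}\lesssim B(t)+|\int_{t_0}^tBB_1|$. The same bound holds for $\nabla X$ on $\{|y|<\varepsilon_0\}$, where it is a smooth function of $\bfm$.

These smaller charts cover $\Gamma_{t_0}$. The transition maps are uniformly bi-Lipschitz and have $C^{3/2}$ norm $O(B(t_0))$. Therefore
\[
B_1(t)\lesssim B(t)+\Big|\int_{t_0}^tBB_1\Big|.
\]
Gr\"onwall's inequality and $\int B^2\le1$ give $B_1\lesssim B$, which proves \eqref{osc2}. Now \eqref{WK} and $1\le\beta_K(t_0)\le\beta_K(t)$ give \eqref{drift}. The bounds on $\bfm$ follow.
\end{proof}

We now remove the high frequency part of the drift from the coordinates.

\begin{lemma}\label{l:sigma}
For each large dyadic $K$ there are uniformly bi-Lipschitz diffeomorphisms $\sigma(t)$ of $\R^n$, with $|\partial_t\sigma|\lesssim K^{-3/2}B^2$, such that the pullback $\tilde Q$ of $Q$ under $\sigma$ has coefficients $\varrho(\tilde\bfm),\gamma(\tilde\bfm)$, where $\|\tilde\bfm\|_{C^{1/2}}\lesssim B$. With $\bfm_{\le K}=P_{\le K}\bfm$, we have
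\begin{equation}\label{split}
|\tilde\bfm-\bfm_{\le K}|\lesssim K^{-1/2}B,\qquad\tilde\bfm=\bfm_{\le K}+\partial_tG+O(K^{-3/4}B^2)
\end{equation}
for a function $G$ satisfying
\begin{equation}\label{G}
|G|\lesssim\min(K^{-3/4},K^{-1}B),\qquad|\partial_tG|\lesssim K^{-1/2}B,\qquad|\nabla G|\lesssim B\log K.
\end{equation}
\end{lemma}

\begin{proof}
Put $W=\sum_{K_1>K}W_{K_1}$ and
\[
\tilde Y=Y-W=P_{\le K}Y+\sum_{K_1>K}\Xi_{K_1}',\qquad\sigma=Y^{-1}\circ\tilde Y.
\]
By \eqref{drift}, $|\nabla W|\lesssim K^{-1/4}$, so $\sigma$ is a bi-Lipschitz diffeomorphism. Also $|\sigma-y|\lesssim\min(K^{-5/4},K^{-3/2}B)$. Differentiating $Y(t,\sigma)=Y-W$ in time gives
\[
|\partial_t\sigma|\lesssim B|\sigma-y|+|\partial_tW|\lesssim K^{-3/2}B^2.
\]
By \eqref{cov}, the coefficients of $\tilde Q$ correspond to $\tilde\bfm=(\nabla\tilde Y,\bN\circ\sigma)$, which has $C^{1/2}$ norm $O(B)$. Moreover,
\[
|\bN\circ\sigma-\bN|\lesssim B|\sigma-y|^{1/2}\lesssim\min(K^{-1/2}B,K^{-3/4}B^2).
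\]
The first bound in \eqref{split} follows.

Next, $\bN-\bn_*=\partial_t\mathbf V$ with $\mathbf V=-\zeta(\bv+(t-t_0)\bn_*)$. Define
\[
G=\sum_{K<K_1\le K^2}\big(\nabla\Upsilon'_{K_1},\,P_{K_1}\mathbf V\big).
\]
Each summand has size $O(K_1^{-1}\beta_{K_1})$ and time derivative $O(K_1^{-1/2}B)$. This gives \eqref{G}. The terms $\nabla\tilde U_{K_1}$ and the frequencies above $K^2$ contribute $O(K^{-1}B^2)$ to the error in \eqref{split}.
\end{proof}

\section{A Strichartz estimate on the boundary}\label{s:bdry}

\begin{proposition}\label{p:scalar}
Let $L,\nu\ge1$ and $\mu=\sqrt{\nu L}$. Let $I'=[t_1,t_2]\subset I$ satisfy $\int_{I'}B^2\le\nu^{-2}$. Suppose that
\[
\partial_tu\pm i\sqrt\nu\,Q^{1/4}u=F,
\]
and that $u(t)$ is spectrally supported where $L/2\le\sqrt{Q(t)}\le2L$. Then
\[
\|u\|_{L^q(I';L^\infty)}\lesssim L^{n/2}\mu^{-1/q}\log(2+\mu)\big(\|u(t_1)\|+\|F\|_{L^1(I';L^2)}\big).
\]
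\end{proposition}

\begin{proof}
We take the plus sign. The energy estimate in $L^2(\varrho\,dy)$ bounds $\|u\|_{L^\infty L^2}$ by the last factor. We have $|I'|\le\nu^{-2}$, so the claim follows from \eqref{bern} when $\mu\lesssim\nu^2$. We may thus assume that $\mu$ is large and $\mu\ge\nu^2$, so that $\mu^{3/2}\le L\le\mu^2$. Choose a dyadic number
\[
K\approx C_0\mu^{4/3},
\]
where $C_0$ is a large constant.

\medskip
\emph{Step 1: change of variables.} Let $\tilde u=u\circ\sigma$, with $\sigma$ from Lemma~\ref{l:sigma}. Since $\|\nabla u\|\lesssim L\|u\|$ and $L|\partial_t\sigma|\lesssim B^2$, the function $\tilde u$ solves the same equation with $\tilde Q$ in place of $Q$, up to an error $O(B^2\|u\|)$.

Let $P=\pi(D/L)$, where $\pi\in C_c^\infty(\R^n\setminus\{0\})$ is real and equals one on a sufficiently wide annulus. Lemma~\ref{l:fc}b) and \eqref{schur} give $\|(1-P)\tilde u\|\lesssim\min(1,L^{-1/2}B)\|u\|$. Since $q\geq2$ and $L\geq\mu$, \eqref{bern} implies
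\begin{equation}\label{Pu}
\|u\|_{L^qL^\infty}\lesssim\|P\tilde u\|_{L^qL^\infty}+L^{n/2}\mu^{-1/q}\|u\|_{L^\infty L^2}.
\end{equation}

Let $p(\bfm,\xi)$ be a real function of $|\xi|_{\gamma(\bfm)}$, smooth and compactly supported in $(0,\infty)$, which equals $|\xi|^{1/2}_{\gamma(\bfm)}$ near the support of $\pi$. By Lemma~\ref{l:fc}b), we can replace $\sqrt\nu\,\tilde Q^{1/4}$ by $\mu\Op_L(p(\tilde\bfm,\xi))$ at the cost $\mu L^{-1/2}B=\nu^{1/2}B$. Define
\[
H=\mu\Op_L\big(p(\bfm_{\le K},\xi)\big),\qquad S=\mu\Op_L\big(\partial_\bfm p(\bfm_{\le K},\xi)\cdot G\big).
\]
Taylor's formula, \eqref{split}, \eqref{G} and $|\partial_t\bfm_{\le K}|\lesssim B$ give
\[
\|\mu\Op_L(p(\tilde\bfm,\xi))-H-\dot S\|\lesssim\mu K^{-3/4}B^2\lesssim B^2.
\]
Therefore
\[
(\partial_t+iH+i\dot S)\tilde u=F_1,\qquad\|F_1\|\lesssim\|F\|+\nu B^2\|u\|.
\]

\medskip
\emph{Step 2: the normal form.} The function $u_1=(1+iS)\tilde u$ satisfies
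\[
(\partial_t+iH)u_1=(1+iS)F_1+[S,H]\tilde u+S\dot S\tilde u .
\]
By \eqref{schur} and \eqref{G}, the norm of $S$ on $L^2$ and on $L^\infty$ is $O(\mu K^{-3/4})=O(C_0^{-3/4})$. Furthermore,
\begin{align*}
\|S\dot S\|&\lesssim\mu^2K^{-3/2}B^2\lesssim B^2,\\
\|[S,H]\|&\lesssim\mu^2L^{-1}\big(\|\nabla G\|_{L^\infty}+K\|G\|_{L^\infty}\big)\lesssim\nu B\log K .
\end{align*}
We fix $C_0$ so large that $P\tilde u=Pu_1-iPS\tilde u$ can be replaced by $Pu_1$ in \eqref{Pu}.

Let $a(t,y,\xi)=\mu\,p(\bfm_{\le K},\xi/L)$. Its Weyl quantization $a^w$ differs from $H$ by $O(\mu L^{-1}K^{1/2}B)=O(\nu B)$. As $\int_{I'}\nu B^2\le1$, we conclude that
\[
\|(\partial_t+ia^w)u_1\|_{L^1L^2}\lesssim\|F\|_{L^1L^2}+\log\mu\,\|u\|_{L^\infty L^2}.
\]

Let $\mathcal S(t,t')$ be the unitary evolution of $\partial_t+ia^w$. After dividing $I'$ into $O(1)$ pieces, we may assume that $\int_{I'}B\le c\nu^{-2}$ with $c$ small. It remains to prove that
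\begin{equation}\label{disp}
\|P\mathcal S(t,t')P\|_{L^1\to L^\infty}\lesssim L^n(1+\mu|t-t'|)^{-n/2},\qquad t,t'\in I'.
\end{equation}
Indeed, $q>\max(2,4/n)$, so the right side has $L^{q/2}$ norm $O(L^n\mu^{-2/q})$ in $t-t'$. The $TT^*$ argument, Young's inequality and Duhamel's formula then give the required bound for $Pu_1$.

\medskip
\emph{Step 3: the dispersive estimate.} Let $t>t'$ and $R=(\mu(t-t'))^{1/2}$. If $R\le1$, then \eqref{disp} is Bernstein's inequality. Otherwise, rescale $[t',t]$ to unit length and take $\ell=R/L$ as the unit of space. The frequency $L$ becomes $R$, and we must show that the rescaled kernel is $O(1)$.

For $i\ge1$ we have $|\nabla^i\bfm_{\le K}|\lesssim K^{i-1/2}B$. Since $R\le\mu^{1/2}/\nu$ and $L=\mu^2/\nu$,
\[
\ell K\lesssim\mu^{-1/6},\qquad\mu\ell^2K^{3/2}\lesssim1,\qquad\mu\ell K^{1/2}\lesssim\nu R.
\]
The rescaled symbol therefore obeys
\begin{equation}\label{symb}
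\|\partial_y^i\partial_\xi^la\|_{L^1L^\infty}\lesssim
\begin{cases}R^{2-l},&i=0,\\ cR^{1-l},&i=1,\\ cR^{-l},&i\ge2.\end{cases}
\end{equation}
In particular, all its derivatives of order at least two are bounded in $L^1L^\infty$.

For real symbols with this property we have the following wave packet bound. If $\phi_{x,\xi}(y)=e^{i\xi\cdot(y-x)-|y-x|^2/2}$, and $(x^t,\xi^t)$ is the Hamilton trajectory of $a$ starting from $(x,\xi)$ at time $t'$, then for every $A$
\begin{equation}\label{packet}
|\mathcal S(t,t')\phi_{x,\xi}(y)|\lesssim_A\langle y-x^t\rangle^{-A}.
\end{equation}
This follows from the phase space kernel bound in \cite[Theorem 2]{MMT}, applied on $O(1)$ subintervals; see also \cite{KT}.

Let $\xi/R$ lie in a small neighborhood of the support of $\pi$. By \eqref{symb} and $|\partial_t\bfm|\lesssim B$, both $\xi^t/R$ and $\bfm_{\le K}(t,x^t)$ vary by $O(c)$ along the trajectory. The linearized Hamilton equations and \eqref{symb} then give
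\[
\frac{\partial x^t}{\partial\xi}=\int a_{\xi\xi}\,dt+O(c)=(\partial_\xi^2p)\big(\bfm_{\le K}(t',x),\xi/R\big)+O(c).
\]
The Hessian of $|\xi|_\gamma^{1/2}$ is nondegenerate. So, for fixed $x$, the map $\xi\mapsto x^t$ is uniformly bi-Lipschitz on each of $O(1)$ balls covering this set of frequencies.

Now expand the kernel of $P$ with pole at $y'$ in the packets $\phi_{x,\xi}$. The coefficients decay rapidly in $|x-y'|$ and in the distance from $\xi$ to $\Sigma=R\operatorname{supp}\pi$. By \eqref{packet}, the kernel of $\mathcal S(t,t')P$ is bounded by a constant times
\[
\iint\langle x-y'\rangle^{-A}\langle\dist(\xi,\Sigma)\rangle^{-A}\langle y-x^t\rangle^{-A}\,d\xi\,dx\lesssim1.
\]
Since $P$ is bounded on $L^\infty$, this proves \eqref{disp}.
\end{proof}

\section{A spectral analysis of the acoustic operator}\label{s:modes}

\subsection{Localization}
Let $(s,w)$ be as in Theorem~\ref{t:str}, and set
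\[
\cE(t)=B(t)E+\|(f,g)(t)\|_\cH,\qquad\text{so that}\quad\int_I\cE\,dt\lesssim E.
\]
Near the center of the chart write $w=\nabla\psi$. We normalize $\psi$ by $\int\psi\theta_*\,dx=0$, where $\theta_*(x)\geq0$ is a fixed interior bump function. Then $g_0=D_t\psi+s$ satisfies $\nabla g_0=g$ and $\int g_0\theta_*\,dx=O(E)$. The Hardy and Poincar\'e inequalities give, locally,
\[
\|\psi\|_{L^2(r^\alpha)}\lesssim E,\qquad\|g_0\|_{L^2(r^\alpha)}\lesssim\cE.
\]

Let $\zeta_1(x)$ be a fixed cutoff, equal to one near the center of the chart, whose support meets $\Omega_t$ only where $|y|,z<\varepsilon_0$. The pair $(\zeta_1s,\nabla(\zeta_1\psi))$ solves \eqref{lin} with the sources
\[
\zeta_1f+(sv+2\kappa rw+\psi\nabla r)\cdot\nabla\zeta_1+\kappa r\psi\Delta\zeta_1,\qquad\nabla(\zeta_1g_0+\psi\,v\cdot\nabla\zeta_1).
\]
These are $O(\cE)$ in $\cH$, and the pair itself is $O(E)$ in $\cH$. We have $\delta_\lambda\lesssim\lambda^{-1}$ and $\|\psi\|_{L^\infty}\lesssim\|w\|_{L^\infty}$. So the product rule, \eqref{c1} and \eqref{c2} give
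\begin{equation}\label{locZ}
Z_J(\zeta_1s,\nabla(\zeta_1\psi))\lesssim Z_J(s,w)+\lambda^{2k_0}E.
\end{equation}
From now on $s,\psi,f,g_0$ denote the localized quantities, extended by zero to $\R^n\times\R_+$.

We work in $L^2(\varrho z^\alpha\,dy\,dz)$, with the operator
\[
\mathcal L=-\kappa z^{-\alpha}\partial_zz^{\alpha+1}\partial_z+\kappa zQ(t)
\]
defined by its quadratic form, with no condition imposed at $z=0$. Put $\tilde s=\mathfrak js$. From \eqref{weak}, \eqref{forms} and $|\partial_t\varrho|\lesssim B$ we get
\begin{equation}\label{model}
\partial_t\tilde s=\mathcal L\psi+\mathfrak r,\qquad\partial_t\psi=-\tilde s+g_0+z^{1/2}g_1,
\end{equation}
where $\|\tilde s\|+\|\mathcal L^{1/2}\psi\|\lesssim E$ and, for all test functions $\theta$,
\begin{equation}\label{moderr}
|\langle\mathfrak r,\theta\rangle|\lesssim\cE\,(\|\theta\|+\|z\nabla\theta\|),\qquad\|\mathcal L^{1/2}g_0\|+\|g_1\|\lesssim\cE .
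\end{equation}

\subsection{Gallery modes}
For $\tau>0$ consider $A_\tau=-\kappa z^{-\alpha}\partial_zz^{\alpha+1}\partial_z+\kappa\tau^2z$ on $L^2_z=L^2(z^\alpha dz)$. Let $\ell_m$ be the normalized multiple of $e^{-z}L_m^{(\alpha)}(2z)$, where $L_m^{(\alpha)}$ is the Laguerre polynomial. Let $\mathcal D_\tau\phi=\tau^{(\alpha+1)/2}\phi(\tau z)$ be the unitary dilation. The functions $\mathcal D_\tau\ell_m$ form an orthonormal basis, and
\[
A_\tau\mathcal D_\tau\ell_m=\tau\nu_m\mathcal D_\tau\ell_m,\qquad\nu_m=1+2\kappa m.
\]
These are the gallery modes of \cite{Av1}. Put
\[
e_m^0=\ell_m,\qquad e^1_m=\nu_m^{-1/2}\sqrt{\kappa z}\,\partial_z\ell_m,\qquad e^2_m=\nu_m^{-1/2}\sqrt{\kappa z}\,\ell_m.
\]
The pairs $(e^1_m,e_m^2)$ are orthonormal in $L^2_z\oplus L_z^2$. By the Laguerre recurrences \cite[\S18.9]{DLMF},
\begin{equation}\label{tri}
z\partial_ze^i_m\text{ is a combination of }e^i_{m-1},\,e^i_m,\,e^i_{m+1}\text{ with coefficients }O(\nu_m).
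\end{equation}

Let $\chi_0^2+\sum_{L\ge2}\chi^2(\cdot/L)=1$ be a smooth dyadic partition on $[0,\infty)$, with $\chi$ supported in $[\frac12,2]$. For dyadic $L\geq 2$ and $N\geq1$, define operators on sequences indexed by $N\le\nu_m<2N$:
\[
\Phi^i(\tau)c=\chi(\tau/L)\sum_mc_m\mathcal D_\tau e^i_m,\qquad\omega(\tau)=\operatorname{diag}(\sqrt{\tau\nu_m}).
\]
By \eqref{tri}, $\|(L\partial_\tau)^l\Phi^i(\tau)\|_{\ell^2\to L^2_z}\lesssim N^l$. We write $\Phi^i$ and $\omega$ for these functions evaluated at $\tau=\sqrt{Q(t)}$. The energy variables are
\[
u^0=\tilde s,\qquad u^1=\sqrt{\kappa z}\,\partial_z\psi,\qquad u^2=\sqrt{\kappa z}\sqrt Q\,\psi,
\]
and the mode amplitudes in the block $(L,N)$ are
\begin{equation}\label{ab}
a=(\Phi^0)^*u^0,\qquad b=\omega(\Phi^0)^*\psi=(\Phi^1)^*u^1+(\Phi^2)^*u^2.
\end{equation}
The last identity is the weak form of the eigenvalue equation. By completeness,
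\begin{equation}\label{synth}
(1-\chi_0^2(\sqrt Q))u^0=\sum_{L,N}\Phi^0a,\qquad(1-\chi_0^2(\sqrt Q))u^i=\sum_{L,N}\Phi^ib\quad(i=1,2).
\end{equation}

\begin{lemma}\label{l:modes}
The amplitudes $c^\pm=a\pm ib$ satisfy
\[
(\partial_t\pm i\sqrt{\nu_m}\,Q^{1/4})c_m^\pm=F_m^\pm,\qquad\|c^\pm\|_{\ell^2L^2}\lesssim E,\qquad\|F^\pm\|_{\ell^2L^2}\lesssim N^2\cE.
\]
\end{lemma}

\begin{proof}
The bound for $c^\pm$ follows from \eqref{ab}. By \eqref{model},
\begin{align*}
\partial_ta-\omega b&=(\Phi^0)^*\mathfrak r+\big(\partial_t(\Phi^0)^*\big)\tilde s,\\
\partial_tb+\omega a&=\omega(\Phi^0)^*(g_0+z^{1/2}g_1)+\big(\partial_t(\omega(\Phi^0)^*)\big)\psi .
\end{align*}
The function $z\ell_m$ also has a three term expansion with coefficients $O(\nu_m)$. With \eqref{tri}, this gives
\[
\|z\partial_z\Phi^0\|+\|z\sqrt Q\,\Phi^0\|+\|z^{1/2}\Phi^0\omega\|\lesssim N.
\]
By \eqref{moderr}, the terms containing $\mathfrak r$, $g_0$ and $g_1$ are therefore $O(N\cE)$. By Lemma~\ref{l:fc}a), $\|\partial_t(\Phi^0)^*\|\lesssim N^2B$.

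For the last term we use the second formula for $b$, written as
\[
\omega(\Phi^0)^*\psi=(\Phi^1)^*\sqrt{\kappa z}\,\partial_z\psi+\tilde\Phi(\sqrt Q)\,L(1-\cR)\sqrt{\kappa z}\,\psi,\qquad\tilde\Phi(\tau)=\Big(\frac\tau L+\frac L\tau\Big)\Phi^2(\tau)^*.
\]
The time derivatives of $(\Phi^1)^*$ and $\tilde\Phi(\sqrt Q)$ are $O(N^2B)$. By the spectral theorem and \eqref{res},
\[
\|L(1-\cR)\phi\|+B^{-1}\|L(\partial_t\cR)\phi\|\lesssim\|\nabla_y\phi\|.
\]
Hence the last term is $O(N^2B\|z^{1/2}\nabla\psi\|)=O(N^2\cE)$.
\end{proof}

\section{The proof of the Strichartz estimates}\label{s:str}

\subsection{Averages over boundary layers}
For $\lambda\geq2$ and integers $j\ge0$, put
\[
z_j=j^2\lambda^{-2},\qquad\Delta_j=j\lambda^{-2}.
\]
For $j\geq1$, a \emph{$j$-bump} is a function $\theta(z)$, supported in $[z_j,z_{j+1}]$, with $|\partial_z^l\theta|\lesssim_l\Delta_j^{-l}(\Delta_jz_j^\alpha)^{-1/2}$ for all $l$. We write $\langle\cdot,\cdot\rangle_z$ for the inner product of $L^2_z$, and $T_j=e^{-\Delta_j^2Q}$.

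\begin{proposition}\label{p:avg}
For every $j$-bump $\theta$, each of the functions
\[
T_j\langle\tilde s,\theta\rangle_z,\qquad T_j\langle\sqrt z\,\partial_z\psi,\theta\rangle_z,\qquad\nabla_yT_j\langle\sqrt z\,\psi,\theta\rangle_z
\]
has $L^q(I;L^\infty_y)$ norm $O\big(j^{1/2}\lambda^{n-1/q}(\log\lambda)^2E\big)$.
\end{proposition}

\begin{proof}
The part $\chi_0^2(\sqrt Q)$ is $O(E)$ by \eqref{bern} and \eqref{grad}. For the rest we use \eqref{synth}. In the third function, \eqref{grad} lets us replace $\nabla_y$ by $\sqrt Q$ in each block. So we must estimate, for each block $(L,N)$, each sign and $i=0,1,2$, the sum
\[
\sum_m\phi_m(\sqrt Q)c^\pm_m,\qquad\phi_m(\tau)=e^{-\Delta_j^2\tau^2}\chi(\tau/L)\langle\mathcal D_\tau e^i_m,\theta\rangle_z.
\]
Let $\mu=\sqrt{NL}$ and $\lambda_L=\lambda(1+\Delta_jL)$. We claim that, for $\tau\approx L$, $l\le2$ and every $A$,
\begin{equation}\label{coef}
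\big\|(\tau\partial_\tau)^l\langle\mathcal D_\tau e^i_m,\theta\rangle_z\big\|_{\ell^2(\nu_m\approx N)}\lesssim_A\min(j,N)^l(1+\mu/\lambda_L)^{-A}.
\end{equation}

First let $l=0$. Bessel's inequality gives the bound $O(1)$. Since $z_j=\lambda^2\Delta_j^2$, the operator $A_\tau$ maps a $j$-bump to $\lambda_L^2$ times a $j$-bump. Likewise, the adjoints of $\sqrt z\,\partial_z$ and $\sqrt z\,\tau$ map it to $\lambda_L$ times a $j$-bump. Repeated use of the eigenvalue equation then gives the decay for $\mu\ge\lambda_L$.

Each derivative $\tau\partial_\tau$ produces the generator $z\partial_z+\frac{\alpha+1}2$ of the dilations. It costs $N$ when it acts on $e_m^i$, by \eqref{tri}. It costs $z_j/\Delta_j=j$ when it is moved to $\theta$. This proves \eqref{coef}.

Define
\[
\varepsilon_m=\|\phi_m\|_{L^\infty}+N^{-2}\|\phi_m(L\,\cdot)\|_{H^2}.
\]
We apply $\|\phi\|_{L^\infty}^2\lesssim\|\phi\|_{L^2}\|\phi\|_{H^1}$ to $\phi_m(L\,\cdot)$, sum in $m$, and use \eqref{coef}. The Gaussian factor absorbs all powers of $\lambda_L/\lambda$, and we obtain
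\[
\|\varepsilon_m\|_{\ell^2}\lesssim j^{1/2}(1+\mu/\lambda)^{-A}.
\]

By Lemmas~\ref{l:fc}a) and \ref{l:modes}, the function $\phi_m(\sqrt Q)c_m^\pm$ solves the equation of Proposition~\ref{p:scalar} with $\nu=\nu_m$. Its source has size
\[
O\big(\varepsilon_m(\|F_m^\pm\|+N^2B\|c^\pm_m\|)\big).
\]
Divide $I$ into $O(N^2)$ intervals $I'$ with $\int_{I'}B^2\le(2N)^{-2}$ and $\int_{I'}\cE\lesssim N^{-2}E$. On each of them, Proposition~\ref{p:scalar} and the Cauchy--Schwarz inequality in $m$ give
\[
\sum_m\|\phi_m(\sqrt Q)c_m^\pm\|_{L^q(I';L^\infty)}\lesssim L^{n/2}\mu^{-1/q}\log(2+\mu)\,\|\varepsilon_m\|_{\ell^2}E.
\]
Summing over the intervals costs $N^{2/q}$. Since $q>4/n$,
\[
L^{n/2}N^{2/q}\le(LN)^{n/2}=\mu^n.
\]
The block $(L,N)$ therefore contributes $O\big(j^{1/2}\mu^{n-1/q}\log(2+\mu)(1+\mu/\lambda)^{-A}E\big)$. There are $O(\log(2+\mu))$ blocks for each dyadic size of $\mu$, and the proposition follows.
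\end{proof}

\subsection{Proof of Theorem~\ref{t:str}}
By \eqref{c1}, it suffices to estimate $Z_0$. A fixed neighborhood of $\Gamma_t$ is covered by $O(1)$ sets $\{\zeta_1=1\}$. Outside this neighborhood we use the interior form of \eqref{c2}. By \eqref{locZ}, it is thus enough to treat the localized pair.

Let $Z=Z_0+Z_J$, and let $\eta>0$ be a small constant. We apply Proposition~\ref{p:avg} with $\lambda/\eta$ in place of $\lambda$, and define $z_j,\Delta_j,T_j$ accordingly. Choose $j$-bumps $\theta_j\ge0$ with $\langle1,\theta_j\rangle_z\approx(\Delta_jz_j^\alpha)^{1/2}$, and form the averages
\[
s_j=\frac{\langle\tilde s,\theta_j\rangle_z}{\langle1,\theta_j\rangle_z},\qquad w_j=\frac{\langle\sqrt z\,\partial_z\psi,\theta_j\rangle_z}{\langle\sqrt z,\theta_j\rangle_z},\qquad\psi_j=\frac{\langle\sqrt z\,\psi,\theta_j\rangle_z}{\langle\sqrt z,\theta_j\rangle_z}.
\]
Set
\[
\mathcal M_j(t)=\Delta_j^{-3/2}\|T_js_j\|_{L^\infty}+\Delta_j^{-1}\big(\|T_jw_j\|_{L^\infty}+\|\nabla_yT_j\psi_j\|_{L^\infty}\big).
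\]
Since $z_j\ge\Delta_j$ and $n+4+\alpha=2k_0+1$, Proposition~\ref{p:avg} gives
\[
\|\mathcal M_j\|_{L^q}\lesssim_\eta j^{-\frac32-\alpha}\lambda^{2k_0+1-\frac1q}(\log\lambda)^2E.
\]
As $\frac32+\alpha>\frac12>\frac1q$, these bounds are summable in $\ell^q$. So $\mathcal M=\sup_j\mathcal M_j$ satisfies
\begin{equation}\label{M}
\|\mathcal M\|_{L^q}\lesssim_\eta\lambda^{2k_0+1-\frac1q}(\log\lambda)^2E.
\end{equation}

It remains to compare point values with these averages. In what follows, implicit constants do not depend on $\eta$. Fix $(y,z)$ with $z\le\eta$, choose $j\ge1$ with $z\in[z_{j-1},z_j]$, and let $\delta$ be the value of $\delta_\lambda$ at this point. On the layer $[z_{j-1},z_{j+1}]$ we have $\delta_\lambda\approx\delta$. The width of the layer is comparable to $\Delta_j\lesssim\eta\delta$.

We use \eqref{c1}, \eqref{DX}, \eqref{forms}, the identity $\nabla_{y,z}\psi=(D\cX)^Tw$, and the $C^{1/4}$ bound for $\bfm$. They show that, for every $y'$ and every $z'$ in the layer,
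\[
\delta^{-\frac32}|s(y,z)-\tilde s(y',z')|+\delta^{-1}|\nabla_{y,z}\psi(y,z)-\nabla_{y,z}\psi(y',z')|\lesssim\Big(\eta+\frac{|y-y'|}\delta\Big)^{\frac14}Z.
\]
By the Gaussian bounds, $T_j$ is an average on the scale $\Delta_j$. Hence
\[
\delta^{-3/2}|s(y,z)-T_js_j(y)|+\delta^{-1}|\partial_z\psi(y,z)-T_jw_j(y)|\lesssim\eta^{1/4}Z.
\]
For the same reason, $\|\psi_j-T_j\psi_j\|_{L^\infty}\lesssim\Delta_j\|\nabla\psi_j\|_{L^\infty}\lesssim\eta\delta^2Z$. So, if $\varphi$ is a mollifier on the scale $\eta^{1/2}\delta$,
\[
\nabla_y\psi(y,z)=\varphi*\nabla\psi_j(y)+O(\eta^{1/8}\delta Z)=\varphi*\nabla T_j\psi_j(y)+O(\eta^{1/8}\delta Z).
\]

For $z\ge\eta$ we use the interior form of \eqref{c2}. Altogether,
\[
Z_0\le C\mathcal M+C_\eta(\lambda^{2k_0}E+Z_J)+C\eta^{1/8}Z_0 .
\]
We fix $\eta$ small enough to absorb the last term. Then \eqref{M} gives \eqref{str}.\qed

\section{The proof of local well-posedness}\label{s:lwp}

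Let $u^h=(r^h,v^h)$, $h\ge h_0$, be the smooth irrotational solutions with the data of Lemma~\ref{l:reg}. These data are $M_0$-admissible for some $M_0=M_0(M)$. Fix $\varepsilon\in(0,\frac18)$ so small that
\begin{equation}\label{eps}
(1+\varepsilon)\Big(2k_0+1-\frac1q\Big)<2k-2\varepsilon.
\end{equation}
We shall choose, in this order, $M_1\gg M_0$, then $h_0$ large, then $T$ small.

\subsection{The bootstrap}
Fix $h_1>h_0$. Assume that, on some interval $[0,T_1]\subset[0,T]$, the solutions $u^h$ with $h_0\le h\le h_1$ exist and have the following properties.
\begin{enumerate}
\item[(i)] They are $M_1$-admissible, and their control parameters satisfy $\|B^h\|_{L^2}\le1$.
\item[(ii)] For $h<h_1$, the boundaries $\Gamma^h_t$ and $\Gamma_t^{h+1}$ are within $2^{-9h/4}$ of each other, and $r^h$, $r^{h+1}$ are as close in the Lipschitz norm as Theorem~\ref{t:IT}c) requires.
\end{enumerate}
These hold for small $T_1$. We shall improve them, with $T$ independent of $h_1$. By continuity and Theorem~\ref{t:IT}a), they then hold on $[0,T]$ for all $h$. Implicit constants may now depend on $M_1$, but not on $h_0$, $h_1$ or $T_1$.

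By Theorem~\ref{t:IT},
\begin{equation}\label{hb}
\|u^h(t)\|_{\cH^{2J}}\lesssim_J2^{2h(J-k)}c_h\quad(J\ge J_0),\qquad D(u^h,u^{h+1})(t)\lesssim2^{-4hk}c_h^2.
\end{equation}

\subsection{Extensions}
Let $\lambda=2^h$. By \eqref{emb} and \eqref{hb}, for large even $J$,
\begin{equation}\label{crude}
|\nabla^Ju^h|\lesssim\lambda^{2J+C},\qquad(r^h)^{J/2}|\nabla^Ju^h|\lesssim\lambda^{J+C}.
\end{equation}
Here and below, the exponent $C$ does not depend on $J$. Interpolation with $|u^h|\lesssim1$ gives $|\nabla^iu^h|\lesssim_i\lambda^{(2+\varepsilon)i}$ for all $i$. By \eqref{Euler}, the same bound holds for space-time derivatives.

For small $T$, the lateral boundary of the space-time domain is covered by finitely many fixed cylinders, in each of which the domain is a uniformly Lipschitz epigraph in a spatial direction. Stein's extension operator \cite[Chapter VI]{St} is bounded on every $W^{i,\infty}$. It integrates only along that direction, so its bounds do not depend on $T_1$.

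We apply it to $r^h$ and to local potentials of $v^h$. We normalize the potentials by Bernoulli's law $\phi_t+\frac12|v^h|^2+r^h=0$, so that they differ by constants on overlaps. We glue the extensions with a partition of unity, matching these constants near each point. The gradient of the glued potential does not depend on the remaining free constant. This gives an extension $\bar u^h$ to a fixed neighborhood of $\Omega^h_t$, with
\begin{equation}\label{ext}
\curl\bar v^h=0,\qquad|\partial_{t,x}^i\bar u^h|\lesssim_i\lambda^{(2+\varepsilon)(i+1)}.
\end{equation}

\subsection{Estimates for the differences}
Let $h_0\le h<h_1$, $\lambda=2^h$, $\Lambda=\lambda^{1+\varepsilon}$, and
\[
(s,w)=\bar u^{h+1}-\bar u^h.
\]
We take $u^h$ as the background and compute $Z_i=Z_i^\Lambda(s,w)$ at frequency $\Lambda$. Let $\tilde\Omega_t^h$ be the $c\Lambda^{-2}$-neighborhood of $\Omega^h_t$. Since $\lambda^{-9/4}\ll\Lambda^{-2}$, assumption (ii) shows that $\tilde\Omega^h_t$ contains $\Omega_t^{h'}$ for $h\le h'\le h_1$. It also shows that $r^h\approx r^{h+1}$ where $r^h\gtrsim\Lambda^{-2}$.

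By \eqref{crude} and \eqref{ext}, the quantity $Z_J$, computed on $\tilde\Omega^h_t$, is $O(\lambda^{C-\varepsilon J})$. We fix $J$ so large that $Z_J\lesssim\lambda^{-2k}$. Then \eqref{c4} and \eqref{hb} give
\begin{equation}\label{dH}
\|(s,w)\|_\cH+\|\delta_\Lambda\nabla s\|_{L^2(r^\alpha)}\lesssim\lambda^{-2k}.
\end{equation}
By \eqref{c3} and \eqref{eps}, it follows that
\begin{equation}\label{dC}
\|(s,w)\|_{C^{5/4}\times C^{3/4}(\tilde\Omega^h_t)}+\lambda^{5/2}\|s\|_{L^\infty(r^h\lesssim\Lambda^{-2})}\lesssim\lambda^{-\varepsilon}.
\end{equation}
Both $r^h$ and $r^{h+1}$ are nondegenerate, so the two boundaries are within $O(\lambda^{-5/2})$ of each other. For large $h_0$, this and \eqref{dC} improve (ii).

On $\Omega_t^h$, the pair $(s,w)$ solves \eqref{lin} with
\[
(f,g)=-\big(w\cdot\nabla s+\kappa s\nabla\cdot w,\ (w\cdot\nabla)w\big)+\mathfrak e,
\]
where $\mathfrak e$ is the error made by $\bar u^{h+1}$ in \eqref{Euler}. This error vanishes on $\Omega_t^{h+1}$. By Taylor's formula, \eqref{ext} and (ii), it is $O(\lambda^{C}(\lambda^{2+\varepsilon}\lambda^{-9/4})^i)$ on $\Omega^h_t$ for every $i$. In particular it is $O(\lambda^{-2k})$.

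Let $Z=Z_0+Z_J$. We have $|w|\le\delta_\Lambda Z$ and $|\nabla w|\lesssim Z$, so \eqref{dH} gives
\[
\|(f,g)\|_\cH\lesssim(1+Z)\lambda^{-2k}.
\]
Theorem~\ref{t:str} at frequency $\Lambda$, together with \eqref{eps}, now yields
\[
\|Z\|_{L^q}\lesssim\lambda^{-\varepsilon}(1+\|Z\|_{L^1}).
\]
For large $h_0$ the last term is absorbed. By Lemma~\ref{l:cell},
\begin{equation}\label{dS}
\|\bar u^{h+1}-\bar u^h\|_{L^q(C^{3/2}\times C^1(\tilde\Omega^h_t))}\lesssim2^{-\varepsilon h}.
\end{equation}

\subsection{Closing the bootstrap}
On $\Omega_t^h$ we write
\begin{equation}\label{tele}
u^h=\bar u^{h_0}+\sum_{l=h_0}^{h-1}(\bar u^{l+1}-\bar u^l).
\end{equation}
By \eqref{dC} and \eqref{dS}, we can fix $h_0$ so large that the sum has norm at most $\frac14$ in both $L^\infty(C^{5/4}\times C^{3/4})$ and $L^q(C^{3/2}\times C^1)$. By \eqref{ext},
\[
\|B^h\|_{L^2}\le\|B^h\|_{L^q}\le C(h_0)T^{1/q}+\tfrac14\le\tfrac12
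\]
for small $T$.

At $t=0$, \eqref{tele} bounds the $C^{5/4}\times C^{3/4}$ norm of $\bar u^{h_0}$ on $\Omega^h_0$ by $M_0+\frac14$. The function $\bar u^{h_0}$ obeys \eqref{ext}, and the domains move with bounded speed. For small $T$ it follows that $u^h(t)$ has norm at most $M_0+1$ in this space, uniformly in $h$.

Finally, $\int B^h\,dt\le T^{1/2}$. So the particle flow of $v^h$ is close to the identity in $C^1$, and $r^h$ changes along it by a factor close to one. The remaining admissibility conditions therefore hold with constants depending only on $M_0$. For a suitable choice of $M_1$ this improves (i), and the bootstrap is closed.

\subsection{Passing to the limit}
The domains $\Omega_t^h$ converge to a domain $\Omega_t$, whose boundary is within $O(2^{-5h/2})$ of $\Gamma_t^h$. By \eqref{dC} and \eqref{dS}, the functions $\bar u^h$ converge on $\Omega_t$ in $L^\infty(C^{5/4}\times C^{3/4})$ and in $L^q(C^{3/2}\times C^1)$. The limit $u$ is an admissible solution of \eqref{Euler} with data $u_0$ and with $B\in L^q$. Uniqueness is Theorem~\ref{t:IT}d).

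With \eqref{hb} known on a common time interval, the remaining statements follow from the frequency envelope argument of \cite[Section 7]{IT}, which we recall. Let $\tilde u^h=\Psi^hu^h$, where $\Psi^h$ is the regularization associated with $\Omega_t$. It samples only the region $r\gtrsim2^{-2h}$, where $r$, $r^h$ and $r^{h+1}$ are comparable. Write
\[
\tilde u^{h+1}-\tilde u^h=(\Psi^{h+1}-\Psi^h)u^{h+1}+\Psi^h(u^{h+1}-u^h).
\]
The regularization and difference bounds of \cite[Proposition 2.10]{IT}, together with \eqref{hb}, give
\[
\|\tilde u^h\|_{\cH^{2J_0}(\Omega_t)}\lesssim2^{2h(J_0-k)}c_h,\qquad\|\tilde u^{h+1}-\tilde u^h\|_{\cH(\Omega_t)}\lesssim2^{-2hk}c_h.
\]
The space $\cH^{2k}$ is the interpolation space between $\cH$ and $\cH^{2J_0}$. Hence $u(t)\in\bH^{2k}$ and, uniformly in $t$,
\begin{equation}\label{tail}
\|u-\tilde u^h\|_{\cH^{2k}(\Omega_t)}\lesssim\Big(\sum_{l\ge h}c_l^2\Big)^{1/2}.
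\end{equation}

Now let $u_{0,j}\to u_0$ in $\bH^{2k}$ be irrotational data as in the theorem, and let $t_j\to t$. By the definition of the topology, the envelopes of the $u_{0,j}$ can be chosen with uniformly small $\ell^2$ tails. For fixed $h$ and large $j$, we may use the same kernels at level $h$ for $u_j$ as for $u$. The regularized data then converge smoothly. So Theorem~\ref{t:IT}b), c) and interpolation give $\tilde u_j^h(t_j)\to\tilde u^h(t)$ in $C^\infty$.

Combining this with \eqref{dC} and \eqref{tail}, we get $u_j(t_j)\to u(t)$ in $\bH^{2k}$. This proves both continuity in time and continuous dependence on the data, and completes the proof of Theorem~\ref{t:lwp}.\qed

\end{document}
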